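# Degenerating Kähler-Ricci flows to a nodal Fano variety

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Fano manifold of dimension $n\ge 3$ which degenerates, with smooth total space, to a K-polystable variety with ordinary double points. Assuming that the automorphism group gains exactly one dimension in the limit, we determine how fast the curvature blows up along the normalized Kähler-Ricci flow on $X$, for every initial metric. The rate is $(t\log t)^{1/3}$ if $n=3$ and $t^{(n-1)/2n}$ if $n\ge4$, and the singularity model is the Stenzel metric. The result applies to the blow-up of a quadric threefold along a general twisted cubic.

## 1. Introduction

### 1.1. Type II singularities on Fano manifolds

Let $X$ be a Fano manifold and let $\omega_t\in 2\pi c_1(X)$ solve
$$\partial_t\omega_t=\omega_t-\operatorname{Ric}\omega_t. \tag{KRF}$$
Set $K(t)=\max_X|\mathrm{Rm}(\omega_t)|$. Equation (KRF) is a rescaling of a Ricci flow that becomes extinct in finite time, and this singularity is of Type II exactly when $K$ is unbounded.

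Whether this can happen was an open question [Tos, Problem 6.5] until the examples of Li–Tian–Zhu [LTZ]. Miao–Tian [MT] then found examples in dimension three, the lowest possible [CCHZ]. These arguments exclude a smooth limit. They leave open the problem of finding the growth of $K(t)$ and the singularity model. Outside Kähler geometry, such information is available for specially constructed solutions, see e.g. [AIK].

We solve this problem for a class of K-semistable manifolds. In this case the flow slows down as it approaches its limit, and the rate is decided by a second order effect.

### 1.2. Statement of the main theorem

#### 1.2.1. Varieties

Let $n=\dim X\ge3$ and let $s:\mathcal X\to\mathbb C$ be a test configuration for $(X,-K_X)$, with fibers $X_s$. We assume:

* **(H1)** $\mathcal X$ is smooth, $X_0$ is singular, and its singularities are ordinary double points (nodes).
* **(H2)** $X_0$ is a K-polystable Fano variety.
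* **(H3)** $\dim\mathrm{Aut}(X_0)=\dim \mathrm{Aut}(X)+1$.

The extra dimension in (H3) comes from the vector field $\xi$ generating the $\mathbb C^*$ action, normalized by $\xi s=s$.

#### 1.2.2. Metrics

Near each node we fix coordinates $z\in\mathbb C^{n+1}$ on $\mathcal X$ in which $s=Q(z):=\sum z_j^2$. The fibers are then pieces of the affine quadrics $V_s=\{Q=s\}$. The quadric $V_1\simeq T^*S^n$ carries the complete Ricci-flat Stenzel metric [Ste].

#### 1.2.3. Results

We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants.

**Main Theorem.** *Assume* (H1)–(H3) *and let $\omega_t$ be any solution of* (KRF) *on $X$.*

1. *As $t\to\infty$,*
$$K(t)\asymp\begin{cases}(t\log t)^{1/3}&\text{if }n=3,\\ t^{\frac{n-1}{2n}}&\text{if }n\ge4.\end{cases}$$
2. *If $t_i\to\infty$ and $|\mathrm{Rm}(\omega_{t_i})|$ is maximal at $x_i$, then a subsequence of $(X,K(t_i)\,\omega_{t_i},x_i)$ converges smoothly to a multiple of the Stenzel metric on $V_1$.*

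**Corollary 1.1.** *Let $X$ be the blow-up of a smooth quadric threefold along a twisted cubic spanning a smooth hyperplane section. Every Ricci flow $g(\tau)$ on $X$ starting at a Kähler metric in a multiple of $c_1(X)$ satisfies, near its extinction time $T$,*
$$\max_X|\mathrm{Rm}(g(\tau))|\asymp\frac{\big(|\log(T-\tau)|\cdot\log|\log(T-\tau)|\big)^{1/3}}{T-\tau}.$$

**Remark 1.2.**

1. The initial metric is not assumed to be symmetric or close to a model. The implied constants may depend on it.
2. Section 3 uses the volume gap theorem for klt singularities. For $n=3$ this is due to Liu–Xu [LiuX]. For $n\ge4$ we rely on the recent preprint [OAI].
3. We know examples satisfying (H1)–(H3) only in dimension three.

### 1.3. Strategy of proof

The guiding idea is due to Biquard and Guenancia [BG]. They glue a Ricci-flat bubble into a singular Kähler-Einstein variety and find that one obstruction survives, attached to the vector field generating the degeneration. This obstruction has a sign, for which a Bochner identity is used, and a computable size, with a logarithm in a borderline case. They cancel it by moving a cone angle. Here there is no parameter to move, and the obstruction drives the flow instead.

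#### 1.3.1. Control of the metric down to the bubble

At a large time, $(X,\omega_t)$ is identified with a fiber $X_s$ close to $X_0$. In Sections 3 and 4 we prove that $\omega_t$ is uniformly equivalent to the Stenzel metric near the nodes. This gives $K\asymp|s|^{-(n-1)/n}$.

#### 1.3.2. Size and sign of the obstruction

Set
$$\Psi(x)=x^2\log\tfrac1x\quad(n=3),\qquad \Psi(x)=x^2\quad(n\ge4).$$
The field $\xi|_{X_0}$ does not deform to a holomorphic field on $X_s$, and its defect in squared $L^2$ norm is of order $\Psi(|s|)$. In Section 5, the Bochner identity converts this into an upper bound for the Ding functional and a lower bound for a small eigenvalue.

#### 1.3.3. Trading the cone angle for time

In Section 6 these two bounds give differential inequalities that force $\Psi(|s|)\asymp 1/t$.

### 1.4. Comparison with earlier work

For $\mathbb P^n$ and a quadric divisor, [BG] computes the bubble scale as a function of the excess angle $\beta-\beta_*$. Our $1/K(t)$ is the same function evaluated at $1/t$. In [BG] the limit metric is explicit and one solution is constructed. Here the limit is not explicit and all solutions are treated, so a priori estimates replace the implicit function theorem.

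That a gluing obstruction can drive a Ricci flow was observed by Brendle–Kapouleas [BK] and Deruelle–Ozuch [DO], who construct ancient or immortal four-dimensional solutions. Section 3 follows Donaldson–Sun [DS] and Spotti–Sun [SS]; see [HZ] for the structure of general singular shrinkers. The iteration in Section 4 is modeled on Hein–Sun [HS] and Chiu–Székelyhidi [CSz].

When the limit is smooth, polynomial convergence is due to Sun–Wang [SW]. The K-semistable case is also the subject of the recent preprint [Pre], whose text we have not consulted. The decay of the energy like $1/t$ is only an intermediate step here, and we claim no novelty for it.

## 2. Geometric setup

We write $dd^c=i\partial\bar\partial$, $\Delta=\operatorname{tr}_\omega dd^c$ and $\mathrm{Sc}=\operatorname{tr}_\omega\operatorname{Ric}$.

### 2.1. The Ding functional

A positively curved metric $\phi$ on $-K_X$ defines a volume form $e^{-\phi}$. Let $\mu$ and $\nu$ be the probability measures proportional to $e^{-\phi}$ and $(dd^c\phi)^n$, and set $u=\log(\nu/\mu)$. Norms $\|\cdot\|$ are taken in $L^2(\mu)$. The flow lifts to
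$$\dot\phi_t=u-\int u\,d\mu,\qquad\int e^{-\phi_t}=1.$$
By Perelman's estimates [ST], $u$, $|\nabla u|$ and $\mathrm{Sc}$ are bounded along the flow, and the metrics are noncollapsed. They also satisfy a uniform Sobolev inequality [Zha].

The Ding functional $\mathcal D$ is the primitive of $\mu-\nu$. Since $X$ is K-semistable by (H2), $\mathcal D$ is bounded below [Li]. We normalize it by $\inf\mathcal D=0$. An automorphism changes $\mathcal D$ by a constant, which must then vanish. So $\mathcal D$ is intrinsically defined on each $X_s$ with $s\neq0$.

The functional $\mathcal D$ is convex along geodesics [Bern], and the speed of a geodesic is pointwise bounded by the uniform distance between its ends. Therefore
$$\mathcal D(\phi)-\mathcal D(\phi')\le\|\mu_\phi-\nu_\phi\|_{L^1}\operatorname{osc}(\phi-\phi').\tag{2.1}$$

Let $\square=\bar\partial^*\bar\partial$ be the Laplacian on $L^2(\mu)$, and write $\nabla f$ for the $(1,0)$ gradient. The Bochner identity [Fut] reads
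$$\|\bar\partial\nabla f\|^2=\|\square f\|^2-\|\bar\partial f\|^2.\tag{2.2}$$
The nonzero eigenvalues of $\square$ are thus at least $1$. The eigenspace $E_1$ for the eigenvalue $1$ consists of the potentials of holomorphic vector fields. We denote the next eigenvalue by $1+\kappa$. Expanding in eigenfunctions, we get for $\int f d\mu=0$
$$0\le\|\bar\partial f\|^2-\|f\|^2\le\|\bar\partial\nabla f\|^2.\tag{2.3}$$

Define $A(t)\ge0$ by
$$A^2=-\int u\,d\mu=\int(e^u-1-u)\,d\mu\asymp\|u\|^2.$$

**Lemma 2.1.** *We have $\sup|u|\to0$. For large $t$, $\dot{\mathcal D}\le-cA^2$ and $\frac{d}{dt}A^2\le-c\kappa A^2$.*

*Proof.* First, $\dot{\mathcal D}=-\int u(e^u-1)d\mu\le -cA^2$. Since $\dot\mu=-\dot\phi\,\mu$ and $\dot u=\Delta u+\dot\phi$, an integration by parts gives
$$\tfrac{d}{dt}A^2=-\big(\|\bar\partial\dot\phi\|^2-\|\dot\phi\|^2\big)\le0.$$
So $A^2$ is nonincreasing and integrable, and $A\to0$. The gradient bound and noncollapsing give $\sup|u|\to0$.

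The invariance of $\mathcal D$ under automorphisms says that $e^u-1$ is orthogonal to $E_1$. Now $\dot\phi$ and $e^u-1$ both differ from $u$ by $O(\sup|u|\cdot\|u\|)$ in $L^2$. Hence the component of $\dot\phi$ orthogonal to $E_1$ has norm at least $\frac12\|u\|$ for large $t$, which gives the last inequality. ∎

### 2.2. Convergence to the central fiber

Fix a sufficiently divisible $k\geq2$. Equip $H^0(X,-kK_X)$ with the norm $\|\sigma\|_t^2=\int|\sigma|^2e^{-k\phi_t}d\mu_t$, and let $\iota_t:X\to\mathbb P^N$ be given by an orthonormal basis $(\sigma_j)$. We use the following results of Chen–Wang and Chen–Sun–Wang [CW, CSW].

* **(a)** The function $\sum|\sigma_j|^2e^{-k\phi_t}$ is bounded above and below by positive constants.
* **(b)** Any sequence $t_i\to\infty$ has a subsequence along which $\iota_{t_i}(X)$ converges in the Hilbert scheme to a klt Fano variety $X_\infty$. The metrics converge to a Kähler-Ricci soliton on $X_\infty$, in the Gromov-Hausdorff sense and smoothly on the regular locus. The metric and analytic topologies of $X_\infty$ agree, and so do its metric and algebraic singular sets.

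Since $u\to0$, the soliton is Kähler-Einstein. So $X_\infty$ is K-polystable [Berm], and $X_\infty\simeq X_0$ by the uniqueness of K-polystable degenerations [BX].

The Kähler-Einstein metrics of $X_0$ form one orbit of $\mathrm{Aut}^\circ(X_0)$, and one of them is invariant under $S^1\subset\mathbb C^*$ [BBEGZ]. We fix such a metric $\omega_{\rm KE}=dd^c\phi_{\rm KE}$, with $\int e^{-\phi_{\rm KE}}=1$. We also embed $\mathcal X$ near $X_0$ in $\mathbb P^N\times\mathbb C$ using $-kK_{\mathcal X/\mathbb C}$.

**Proposition 2.2.** *Any sequence $t_i\to\infty$ has a subsequence for which there are $s_i\to0$ and isomorphisms $X\simeq X_{s_i}$ with the following properties.*

1. *The maps $\iota_{t_i}$ differ from the given embeddings of $X_{s_i}$ by a convergent sequence of projective transformations.*
2. *The metrics $\phi_{t_i}$ are uniformly bounded with respect to a smooth metric on $-K_{\mathcal X/\mathbb C}$, and converge to $\phi_{\rm KE}$ smoothly away from the nodes.*

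*Proof.* Let $G=\mathrm{Aut}(X_0)$. We use the local structure of K-moduli [ABHX]. There is an affine $G$-scheme $Z$ with a fixed point $0$, carrying an equivariant family with fiber $X_0$ over $0$. The stack $[Z/G]$ is étale over the K-moduli stack, and is the pull-back of an étale neighborhood $Z/\!/G$ of $[X_0]$ in the moduli space.

It follows that small deformations of $X_0$ are induced from $Z$. Moreover the points near $0$ with fiber $X$ lie in a single orbit $Gx$, which has stabilizer $\mathrm{Aut}(X)$ and contains $0$ in its closure. By (H3) this orbit is a curve. By the Hilbert-Mumford criterion, each of its components is the orbit of a one-parameter subgroup tending to $0$, so its closure has a single branch at $0$.

The classifying map $b$ of $\mathcal X$ is nonconstant, so it covers a neighborhood of $0$ in one of these branches. The varieties $\iota_{t_i}(X)$ are classified by points $x_i\to0$ of $Gx$. After extracting a subsequence and acting by a fixed element of $G$, we have $x_i=b(s_i)$ with $s_i\to0$. Since $G^\circ$ preserves the branch, we can act by a further element of $G^\circ$ to make the limit metric equal to $\omega_{\rm KE}$. This proves 1, and 2 follows from (a) and (b). ∎

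We call such sequences *adapted*. To prove an estimate between functions of $t$ for all large $t$, it suffices, by contradiction, to prove it along every adapted sequence with constants depending on the sequence.

We need an intrinsic substitute for $|s_i|$. Let $\Lambda(t)$ be the maximum of the norm of the second fundamental form of $\iota_t(X)\subset\mathbb P^N$, and set $\mathbf s(t)=\Lambda(t)^{-2}$.

**Lemma 2.3.** *The function $\log\mathbf s$ is locally Lipschitz, with $|\frac{d}{dt}\log\mathbf s|\le CA$. Along an adapted sequence, $\mathbf s(t_i)\asymp|s_i|$.*

*Proof.* By (a),
$$\Big|\frac{d}{dt}\|\sigma\|_t^2\Big|=(k+1)\Big|\int\dot\phi\,|\sigma|^2e^{-k\phi}d\mu\Big|\le CA\|\sigma\|_t^2.$$
So the Fubini-Study metric on $\mathbb P(H^0(X,-kK_X)^*)$ changes at relative rate at most $CA$. The second fundamental form, as a section of $S^2T^*_X\otimes N_X$, is a projective invariant. Only its norm varies, and the first claim follows.

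The map $\mathcal X\to\mathbb P^N$ is an immersion at each node, since a node has embedding dimension $n+1$. The second fundamental form of $V_s\subset\mathbb C^{n+1}$ has norm $\asymp|z|^{-1}$, and $\min_{V_s}|z|^2=|s|$. With Proposition 2.2(1), this gives the second claim. ∎

### 2.3. The Stenzel metrics

Set $\gamma=2-\frac2n$ and $B_R=\{|z|<R\}$. Let $\Omega_s=dz/dQ$ be the residue form on $V_s$. We use it to trivialize $K_{\mathcal X/\mathbb C}$ near the nodes. Let $\mathrm{vol}_s$ be the multiple of $i^{n^2}\Omega_s\wedge\overline\Omega_s$ normalized by $(dd^c|z|^\gamma)^n=\mathrm{vol}_0$. It is invariant under $SO(n+1,\mathbb C)$, and proportional to $|z|^{-2}$ times the Euclidean measure of $V_s$.

The Stenzel potentials $\rho_s$ on $V_s$ satisfy
$$(dd^c\rho_s)^n=\mathrm{vol}_s,\qquad \rho_{\lambda^2s}(\lambda z)=|\lambda|^\gamma\rho_s(z),\qquad0\le\rho_s\le C|z|^\gamma.$$
They converge smoothly away from the origin to $\rho_0=|z|^\gamma$ as $s\to0$. By scaling, $dd^c\rho_s\asymp|z|^{-2/n}\omega_{\rm euc}$ and its curvature is $O(|z|^{-\gamma})$. It is not flat.

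We have $\mathrm{vol}_s(B_R)\le CR^{2n-2}$. For $R^2\ge2|s|$, the image of $\mathrm{vol}_s$ under $|z|$ is $\asymp R^{2n-3}dR$. In particular
$$|s|^2\int_{V_s\cap B_1}|z|^{-4}\,\mathrm{vol}_s\asymp\Psi(|s|).\tag{2.4}$$

By [HS, Theorem 2.14], a homogeneous harmonic function on $V_0$ of degree in $(0,2]$, with respect to the distance, is the sum of two terms. The first is pluriharmonic, hence the real part of a linear form. The second is harmonic of degree 2 with holomorphic gradient. This gradient is a divergence-free linear vector field, so the second term has the form $\Xi\cdot\rho_0:=\frac{d}{d\tau}\big|_{0}\rho_0(e^{\tau\Xi}z)$ with $\Xi\in\mathfrak{so}(n+1,\mathbb C)$.

Separation of variables then shows that a harmonic function $w$ on $(V_0\cap B_1)\setminus\{0\}$ with $|w|\le1$ satisfies, on $B_{1/2}$,
$$w=\operatorname{Re}\ell+\Xi\cdot\rho_0+O(|z|^{\gamma+\alpha}).\tag{2.5}$$
Here $\ell$ is affine, $\alpha=\alpha(n)>0$, and $\ell$, $\Xi$ and the implied constant are bounded in terms of $n$. In particular $w=w(0)+O(|z|)$.

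Finally, we extend $|z|$ to a smooth positive function on the complement of the nodes in $\mathcal X$, and we fix a Hermitian metric $\omega_{\mathcal X}$ on $\mathcal X$.

## 3. The tangent cone at a node

We do not assume that $X_0$ is a limit of Kähler-Einstein manifolds, so the results of [CSz] do not apply directly. The aim of this section is the following substitute.

**Proposition 3.1.** *At each node there are $r_j\to0$, linear maps $T_j$ with $T_j^{-1}\to0$ and $Q\circ T_j=c_jQ$, and holomorphic functions $h_j$ on $B_2$, such that in the coordinates $w=T_jz$*
$$r_j^{-2}\phi_{\rm KE}-\operatorname{Re}h_j\longrightarrow|w|^\gamma\quad\text{in }C^\infty_{\rm loc}\big((V_0\cap B_2)\setminus\{0\}\big).$$

### 3.1. Known results

Let $x_0$ be the node and $\mathcal O$ its local ring. We use four facts.

* **(T1)** The tangent cones $\mathcal C$ at $x_0$ are Ricci-flat Kähler cones. The convergence is smooth on their regular part, which has full measure, and volumes of balls converge [CW].
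* **(T2)** Each $\mathcal C$ is a normal affine variety whose metric and algebraic singular sets agree [Hal]. It is klt, and its metric is a weak Ricci-flat cone metric [HSz]. Let $R=\bigoplus R_d$ be its coordinate ring, graded by the degree of growth. The grading minimizes the normalized volume, so the degrees $d$ are algebraic numbers, and
$$\widehat{\mathrm{vol}}(\mathcal C)=n^n\lim_{d\to\infty}\frac{n!\dim R_{\le d}}{d^n}=n^n\,\Theta(\mathcal C),$$
where $\Theta$ is the volume density [DS, HS, LX].
* **(T3)** A node has $\widehat{\mathrm{vol}}=2(n-1)^n$, and its minimizing valuation is the order of vanishing, uniquely up to scale [LL, XZ]. Any other singular klt germ has smaller normalized volume [LiuX, OAI].
* **(T4)** For a graded sequence of $\mathfrak m$-primary ideals $\mathfrak a_d\subset\mathcal O$ with $\operatorname{lct}(\mathfrak a_d)\le n/d$, we have [Liu, Cut]
$$2(n-1)^n\le n^n\lim_{d\to\infty}\frac{n!\dim\mathcal O/\mathfrak a_d}{d^n}.$$

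Set $\|f\|_r^2=r^{-2n}\int_{B(x_0,r)}|f|^2\omega_{\rm KE}^n$. The Sobolev inequality passes to $X_0$, and the nodes have zero capacity. So Moser iteration bounds a holomorphic function $f$ on $B(x_0,\lambda r)$ by $C_\lambda\|f\|_r$, for each $\lambda<1$. By (T1), holomorphic functions with $\|f_j\|_{r_j}\le C$ and $r_j\to0$ subconverge to a holomorphic function on the unit ball of a tangent cone. The norms on smaller balls converge as well.

### 3.2. Proof of Proposition 3.1

**Step 1. Orders of vanishing.** Let $d$ be transcendental. We claim that for $r$ small, depending only on $d$, every holomorphic $f$ satisfies
$$\|f\|_r\le2^d\|f\|_{r/2}\ \Longrightarrow\ \|f\|_{r/2}\le2^d\|f\|_{r/4}.\tag{3.1}$$
Otherwise we get a limit $f$ on a tangent cone with $\|f\|_1\le2^d$, $\|f\|_{1/2}=1$ and $\|f\|_{1/4}\le2^{-d}$. On a cone, $\|f\|_{1/2}^2\le\|f\|_1\|f\|_{1/4}$, with equality only for homogeneous functions. So $f$ is homogeneous of degree $d$, contrary to (T2).

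By (3.1), for $f\in\mathcal O\setminus\{0\}$ the limit
$$v(f)=\lim_{r\to0}\log_2\big(\|f\|_r/\|f\|_{r/2}\big)\in[0,\infty]$$
exists along dyadic radii. It is the order of decay of $\sup_{B(x_0,r)}|f|$. So the sets $\mathfrak a_d=\{v\ge d\}\cup\{0\}$ are ideals, with $\mathfrak a_d\mathfrak a_{d'}\subset\mathfrak a_{d+d'}$.

We have $\operatorname{lct}(\mathfrak a_d)\le n/d$. Indeed, $\omega_{\rm KE}^n\asymp\mathrm{vol}_0$ and balls are noncollapsed. So if the $f_k$ generate $\mathfrak a_d$ and $\epsilon>0$, then
$$\int_{B(x_0,r)}\Big(\sum|f_k|^2\Big)^{-a}\mathrm{vol}_0\ge c\,r^{2n-2a(d-\epsilon)}.$$
This is unbounded as $r\to0$ whenever $a>n/d$ and $\epsilon$ is small.

**Step 2. The cone is $V_0$.** Fix a tangent cone $\mathcal C$ obtained along dyadic radii $r_j$. Let $d$ be transcendental, and let $\mathcal V\subset\mathcal O$ be a finite dimensional space with $\mathcal V\cap\mathfrak a_d=0$.

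By (3.1) and the compactness of $\mathbb P(\mathcal V)$, we have $\|f\|_r\le2^d\|f\|_{r/2}$ for all $f\in\mathcal V$ and all small dyadic $r$. Hence bases of $\mathcal V$ that are orthonormal at scale $r_j$ subconverge, on all of $\mathcal C$, to an orthonormal family in $R_{\le d}$. Therefore
$$\dim\mathcal O/\mathfrak a_d\le\dim R_{\le d}.\tag{3.2}$$

By (T2) and (T4), $\widehat{\mathrm{vol}}(\mathcal C)\ge2(n-1)^n$. Since $x_0$ is singular, $\Theta(\mathcal C)<1$, so the vertex of $\mathcal C$ is singular. By (T3) the vertex is a node, and $R$ is the ring of $V_0$, generated in degree $d_1=\frac n{n-1}$. The uniqueness of the Kähler-Einstein metric on the projective quadric gives $\mathcal C\simeq(V_0,dd^c\rho_0)$.

**Step 3. The linear forms give coordinates.** By (3.2) with $d<d_1$, we have $v\ge d_1$ on the maximal ideal. Suppose that a nonzero linear form $y_1$ has $v(y_1)\ge d_1+\epsilon$. Complete it to a basis $y_1,\dots,y_{n+1}$ in which $y_{n+1}^2$ occurs in $Q$. Then $1$ and $y_{n+1}$ generate $\mathcal O$ over $\mathbb C\{y_1,\dots,y_n\}$. Counting monomials gives
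$$n^n\lim_{d\to\infty}\frac{n!\dim\mathcal O/\mathfrak a_d}{d^n}\le\frac{2n^n}{(d_1+\epsilon)d_1^{n-1}}<2(n-1)^n,$$
contrary to (T4). So $v=d_1$ on all nonzero linear forms.

Apply Step 2 to the space of linear forms, with $d$ slightly larger than $d_1$. The limits vanish at the vertex. Indeed, for a transcendental $d'\in(0,d_1)$, (3.1) forces $\|f\|_r>2^{d'}\|f\|_{r/2}$ at all small dyadic scales. So there are linear maps $T_j$ such that $T_jz$ converges to the standard embedding $\mathcal C\simeq V_0$.

After normalization, the quadratic forms $Q\circ T_j^{-1}$ subconverge to a nonzero form vanishing on $V_0$, hence to a multiple of $Q$. Correcting $T_j$ by matrices tending to the identity, we get $Q\circ T_j=c_jQ$. In the coordinates $w=T_jz$, the forms $r_j^{-2}\omega_{\rm KE}$ then converge to $dd^c|w|^\gamma$ smoothly on compact subsets of $V_0\setminus\{0\}$. These compact sets shrink to $x_0$ in the coordinates $z$, so $T_j^{-1}\to0$.

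**Step 4. Potentials.** Let $U=(V_0\cap B_2)\setminus\{0\}$. Since $V_0$ has depth $n\ge3$, we have $H^1(U,\mathcal O_U)=0$. So the range of $dd^c$ on $C^\infty(U,\mathbb R)$ is the closed subspace of $d$-exact real $(1,1)$-forms. By the open mapping theorem, $r_j^{-2}\phi_{\rm KE}-|w|^\gamma$ tends to zero modulo pluriharmonic functions.

As $U$ is simply connected and $V_0$ is normal, these pluriharmonic functions are real parts of holomorphic functions on $V_0\cap B_2$. The latter extend to $B_2$. ∎

## 4. The flow near the vanishing spheres

### 4.1. Local flows

A *local flow* consists of a parameter $0<|s|\le\frac1{16}$, a solution $\omega(\tau)$ of $\partial_\tau\omega=-\operatorname{Ric}\omega$ on $(V_s\cap B_1)\times[-1,0]$, and a potential $\varphi$ of $\omega(0)$. We set $f=\log(\omega(0)^n/\mathrm{vol}_s)$.

At time $0$ we have $\Delta f=-\mathrm{Sc}$ and $\Delta\varphi=n$. Let $m$ be plurisubharmonic with $(dd^cm)^n=\mathrm{vol}_s$, and assume $|\varphi|,|m|\le M$. The maximum principle gives, for any constant $a$,
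$$\sup_{B_R}|f-a|\le\sup_{\partial B_R}|f-a|+CM\sup|\mathrm{Sc}|.\tag{4.1}$$
If $|f|\le1$, comparing $\varphi$ with $e^{\pm\sup|f|/n}m$ gives
$$\sup_{B_R}|\varphi-m|\le\sup_{\partial B_R}|\varphi-m|+CM\sup|f|.\tag{4.2}$$
All suprema are taken on $V_s$.

**Lemma 4.1.** *Given $\eta>0$ and $k\in\mathbb N$, there is $\delta>0$ with the following property. If $|\varphi-\rho_s|$, $|f|$ and $|\mathrm{Sc}|$ are at most $\delta$, then $\|\varphi-\rho_s\|_{C^k}\le\eta$ on $V_s\cap\{\eta\le|z|\le1-\eta\}$.*

*Proof.* These regions and the functions $\rho_s$ form a compact smooth family. The function
$$w(\tau)=\varphi-\rho_s+\int_0^\tau\log\frac{\omega(\tau')^n}{\mathrm{vol}_s}\,d\tau'$$
solves $\partial_\tau w=\log\big((dd^c\rho_s+dd^cw)^n/(dd^c\rho_s)^n\big)$. Since $\partial_\tau^2w=-\mathrm{Sc}$, we have $|w|+|\partial_\tau w|\le C\delta$.

We apply the parabolic version of Savin's theorem [Wan, Theorem 1.1]. It concerns a parabolic equation that is smooth and uniformly elliptic near the solution $0$, and gives an interior $C^{2,\alpha}$ bound, with small $C^2$ norm, for any solution that is small in $L^\infty$. Schauder estimates and interpolation conclude. ∎

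### 4.2. Improvement from one scale to the next

Given $\epsilon>0$, we say that a local flow is *$\delta$-good* if
$$|\varphi-\rho_s|\le\delta,\qquad|f|\le\epsilon\delta,\qquad|\mathrm{Sc}|\le\epsilon^2\delta.$$

**Lemma 4.2.** *There are $\theta\in(0,\frac18)$ and $C_0$ such that the following holds for all small $\epsilon$. Consider a $\delta$-good local flow with $\delta,|s|\le\epsilon$. Then there are $g\in SO(n+1,\mathbb C)$, $a\in\mathbb R$ and an affine function $\ell$, with $|g-1|+|a|+\sup_{B_1}|\ell|\le C_0\delta$, such that*
$$\omega'(\tau)=\lambda^{-1}P^*\omega(\lambda\tau),\qquad\varphi'=\lambda^{-1}(\varphi-\operatorname{Re}\ell)\circ P$$
*is a $\frac\delta2$-good local flow on $V_{s/\theta^2}$. Here $P(z)=\theta gz$ and $\lambda=e^a\theta^\gamma$.*

*Proof.* The constants $\theta$ and $C_0$ will depend only on those in (2.5). Suppose that the statement fails along a sequence with $\epsilon\to0$; we omit the index. Then $\delta,s\to0$, and by Lemma 4.1, $\omega(0)\to dd^c\rho_0$ smoothly on compact subsets of $(V_0\cap B_1)\setminus\{0\}$.

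The functions $(\varphi-\rho_s)/\delta$ and $f/(\epsilon\delta)$ are bounded by $1$. They solve linear elliptic equations whose coefficients converge to those of the cone Laplacian and whose right hand sides are $O(\epsilon)$. So they subconverge, locally uniformly, to harmonic functions $w$ and $F$ bounded by $1$.

Write $w=\operatorname{Re}\ell_0+\Xi\cdot\rho_0+O(|z|^{\gamma+\alpha})$ as in (2.5). Set
$$g=e^{-\delta\Xi},\qquad\ell=\delta\ell_0,\qquad na=\epsilon\delta F(0),\qquad m=\rho_s\circ g^{-1}+\operatorname{Re}\ell.$$
Then $(dd^cm)^n=\mathrm{vol}_s$. On $\partial B_{2\theta}$ we have
$$|f-na|\le(C\theta+o(1))\,\epsilon\delta,\qquad|\varphi-m|\le(C\theta^{\gamma+\alpha}+o(1))\,\delta.$$
By (4.1) and (4.2), the same bounds hold on $B_{2\theta}$, which contains $P(B_1)$.

With $s'=s/\theta^2$, the rescaled flow satisfies
$$f'=f\circ P-na,\qquad\mathrm{Sc}'=\lambda\,\mathrm{Sc}\circ P,\qquad\varphi'-\rho_{s'}=\lambda^{-1}(\varphi-m)\circ P+(e^{-a}-1)\rho_{s'}.$$
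Since $a=o(\delta)$, it is eventually $\frac\delta2$-good, provided $\theta$ was chosen with $C\theta^\alpha$ and $C\theta$ at most $\frac14$. This is a contradiction. ∎

We fix such an $\epsilon$, with $\epsilon\le\theta^2/16$.

**Proposition 4.3.** *There is $\delta_0>0$ such that any sequence of $\delta_0$-good local flows with $s_i\to0$ has the following properties, after extraction.*

1. *On $V_{s_i}\cap B_{1/4}$, we have $\omega_i(0)\asymp|z|^{-2/n}\omega_{\rm euc}$ and $|\mathrm{Rm}|\le C|z|^{-\gamma}$.*
2. *The pull-backs of $|s_i|^{-\gamma/2}\omega_i(0)$ by $z\mapsto\sqrt{s_i}\,z$ converge in $C^\infty_{\rm loc}(V_1)$ to $b\,g^*dd^c\rho_1$, for some $b>0$ and $g\in SO(n+1,\mathbb C)$.*
3. *If $\varphi_i\to\varphi_0$ away from the origin, then $\varphi_0=b|gz|^\gamma+\operatorname{Re}\ell+e$, with $\ell$ affine and $|\nabla^ke|=o(|z|^{\gamma-k})$ at the origin for all $k$.*

*Proof.* Iterate Lemma 4.2 until the first step $N_i$ at which $|s_i|\theta^{-2N_i}>\epsilon$. We have $N_i\to\infty$, and the flow at step $k$ is $2^{-k}\delta_0$-good. In the original coordinates,
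$$\big|\varphi_i-b_k\,\rho_{s_i}\circ g_k^{-1}-\operatorname{Re}\ell_k\big|\le C2^{-k}\theta^{k\gamma}\delta_0\quad\text{on }g_k(B_{\theta^k}).$$
The increments of $b_k$ and $g_k$ are at most $C2^{-k}\delta_0$. Those of $\ell_k$ are at most $C2^{-k}\theta^{k\gamma}\delta_0$ on $B_{\theta^k}$.

Apply Lemma 4.1 at every step, with $\eta\le\min(\theta/8,\sqrt\epsilon)$ small. At the last step the condition $|z|\ge\eta$ holds automatically on the quadric. So the resulting regions cover $V_{s_i}\cap B_{1/4}$, and 1 follows.

For 2, apply Lemma 4.1 at step $N_i-j$, with $j$ fixed and arbitrary. The parameter of the quadric is then bounded below, while $2^{-(N_i-j)}\delta_0\to0$.

For 3, let $i\to\infty$ with $k$ fixed, and then sum the increments. The affine functions converge because $\gamma>1$. The derivative estimates come from Lemma 4.1. ∎

### 4.3. Application to the global flow

**Theorem 4.4.** *Along an adapted sequence, $\omega_{t_i}\asymp|z|^{-2/n}\omega_{\mathcal X}$ on $X_{s_i}$, and $K(t_i)\asymp|s_i|^{-\gamma/2}$. Item 2 of the Main Theorem holds. Moreover, after a linear change of the coordinates $z$ preserving $Q$, we have near each node*
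$$\phi_{\rm KE}=b|z|^\gamma+\operatorname{Re}h+e,\qquad|\nabla^ke|=o(|z|^{\gamma-k}),\tag{4.3}$$
*with $b>0$ and $h$ holomorphic.*

*Proof.* The family $\tilde\omega_i(\tau)=(1-\tau)\,\omega_{t_i-\log(1-\tau)}$, for $\tau\in[-1,0]$, is an unnormalized flow with bounded scalar curvature. Fix $j$ and use the coordinates $w$ of Proposition 3.1. Consider on $V_{c_js_i}$ the local flow
$$\omega(\tau)=r_j^{-2}\tilde\omega_i(r_j^2\tau),\qquad\varphi=r_j^{-2}\phi_{t_i}-\operatorname{Re}h_j.$$
It has $|\mathrm{Sc}|\le Cr_j^2$. On $\partial B_1$, the functions $\varphi-\rho_{c_js_i}$ and $f$ are as small as we wish if $j$ is large and then $i$ is large.

Up to a constant, $f$ equals $u-\phi_{t_i}$, whose oscillation is bounded independently of $i$ and $j$. Hence $f$ is uniformly bounded. So is $\varphi$, from above by its boundary values and from below by comparison with a multiple of $\rho_{c_js_i}$. Now (4.1) and (4.2) show that, for one fixed large $j$, the local flow is $\delta_0$-good for all large $i$.

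We conclude by Proposition 4.3 and the smooth convergence away from the nodes. The lower bound for $K(t_i)$ holds because the Stenzel metric is not flat. The bound $|\mathrm{Rm}|\le C|z|^{-\gamma}$ then places the points of maximal curvature in $\{|z|\le C|s_i|^{1/2}\}$, where Proposition 4.3(2) applies. ∎

## 5. Estimating the error and the obstruction

### 5.1. The error

**Proposition 5.1.** *There is a continuous metric $\Phi$ on $-K_{\mathcal X/\mathbb C}$ near $X_0$, smooth away from the nodes and extending $\phi_{\rm KE}$, whose restrictions $\hat\phi_s$ to $X_s$ satisfy*
$$dd^c\hat\phi_s\asymp|z|^{-2/n}\omega_{\mathcal X},\qquad\mathcal D(\hat\phi_s)\le C\,\Psi(|s|).$$

*Proof.* **Step 1. Construction.** Extend the function $e$ of (4.3) to $\mathbb C^{n+1}\setminus\{0\}$, using a retraction onto $V_0\setminus\{0\}$ that commutes with real dilations and a dilation invariant cut-off. This preserves the bounds on $e$. Then (4.3) defines an extension $\Phi$ near the node, with
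$$dd^c\Phi\asymp|z|^{-2/n}\omega_{\rm euc},\qquad|\nabla^kdd^c\Phi|\le C_k|z|^{-2/n-k},\qquad|d\Phi|\le C.\tag{5.1}$$
Patch it with any smooth extension of $\phi_{\rm KE}$ away from the nodes. The result is positively curved on the fibers near $X_0$. Finally, average over $S^1$. This action fixes the nodes and $\phi_{\rm KE}$, so all the above properties persist.

**Step 2. Second variation.** Let $\chi_\tau$ be the pull-back of $\hat\phi_{e^\tau}$ to $X$ by the $\mathbb C^*$ action, and set $\dot\chi=\partial_\tau\chi$. The metric $\chi_\tau$ depends only on $\sigma=\operatorname{Re}\tau$. The function $\dot\chi$ is bounded, by (5.1).

Let $W$ be the $(1,0)$ vector field with $Ws=1$ that is $dd^c\Phi$-orthogonal to the fibers. By (5.1), $|W|\le C|z|^{-1}$ and $|\nabla W|\le C|z|^{-2}$ with respect to $\omega_{\mathcal X}$. On each fiber,
$$\nabla\dot\chi=\xi-sW,\qquad\mathsf c:=\partial_\tau\partial_{\bar\tau}\chi-|\bar\partial\dot\chi|^2=|s|^2\,\partial\bar\partial\Phi(W,\overline W).$$
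Hence both $|\bar\partial\nabla\dot\chi|^2$ and $|\mathsf c|$ are at most $C|s|^2|z|^{-4}$. Differentiating $\mathcal D$ twice gives
$$\partial_\tau\partial_{\bar\tau}\mathcal D(\chi_\tau)=\int\mathsf c\,(d\mu-d\nu)+\|\bar\partial\dot\chi\|^2-\Big\|\dot\chi-\int\dot\chi\,d\mu\Big\|^2.$$
Near the nodes, $\mu\asymp\nu\asymp\mathrm{vol}_s$. So (2.3) and (2.4) yield
$$\Big|\frac{d^2}{d\sigma^2}\mathcal D(\chi_\sigma)\Big|\le C\,\Psi(e^\sigma).\tag{5.2}$$

**Step 3. The limit.** The function $U=\log\big((dd^c\hat\phi_s)^n/e^{-\hat\phi_s}\big)$ on the total space is bounded and satisfies $|dU|\le C|z|^{-1}$. It equals a constant $U_0$ on $X_0$, since $\phi_{\rm KE}$ is Kähler-Einstein. We claim that $|U-U_0|\le C|s||z|^{-2}$. If $|s|\le c|z|^2$, this follows by flowing along $W$ to $X_0$. Otherwise it follows from the boundedness of $U$.

Therefore $\|\mu-\nu\|_{L^1}\le C|s|$ for the metric $\hat\phi_s$. As $\dot\chi$ is bounded, $\frac d{d\sigma}\mathcal D(\chi_\sigma)\to0$ when $\sigma\to-\infty$. Integrating (5.2) twice, we find a constant $\mathcal D_\infty\ge0$ with
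$$|\mathcal D(\hat\phi_s)-\mathcal D_\infty|\le C\Psi(|s|).$$
For any fixed $\phi'$, (2.1) gives $\mathcal D(\chi_\sigma)-\mathcal D(\phi')\le Ce^\sigma(1+|\sigma|)\to0$. So $\mathcal D_\infty=\inf\mathcal D=0$. ∎

**Corollary 5.2.** *Along an adapted sequence, $\mathcal D(\phi_{t_i})\le C\Psi(|s_i|)+o(1)\,A(t_i)$.*

*Proof.* By (2.1) and Proposition 5.1, it suffices to prove that $\phi_{t_i}-\hat\phi_{s_i}\to0$ uniformly. This holds away from the nodes. Near a node, the functions $\pm(\phi_{t_i}-\hat\phi_{s_i})+C\hat\phi_{s_i}$ are plurisubharmonic, by Theorem 4.4. Hence
$$\sup_{B_R}|\phi_{t_i}-\hat\phi_{s_i}|\le\sup_{\partial B_R}|\phi_{t_i}-\hat\phi_{s_i}|+C\operatorname{osc}_{B_R}\Phi.$$
Let $i\to\infty$ and then $R\to0$. ∎

### 5.2. The obstruction

The next lemma measures the failure of $\xi|_{X_0}$ to deform holomorphically. The norm of $\bar\partial\zeta$ is conformally invariant, and we compute it with the Euclidean metric.

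**Lemma 5.3.** *Fix $R_0$ small. Let $\zeta_i$ be smooth $(1,0)$ vector fields on $V_{s_i}\cap \overline B_{R_0}$, with $s_i\to0$, converging to $\xi|_{V_0}$ on $\partial B_{R_0}$. Then, for large $i$,*
$$\mathcal E_i:=\int_{V_{s_i}\cap B_{R_0}}|\bar\partial\zeta_i|^2\,\mathrm{vol}_{s_i}\ge c\,\Psi(|s_i|).$$

*Proof.* We omit the index. Averaging over $SO(n+1,\mathbb R)$ does not increase $\mathcal E$, so we may replace $\zeta$ by its average. The average of $\xi$ is an invariant holomorphic field, hence of the form $h(Q)z$. The identity $\xi Q=Q$ gives $h=\frac12$.

Let $z\in V_s$ with $R^2:=|z|^2\ge2|s|$. Its stabilizer is $SO(n-1)$, whose fixed vectors are spanned by $z$ and $\bar z$, because $n\ge3$. The group is transitive on the level sets of $R$. Thus
$$\zeta=F(R)\,Y,\qquad Y=z-\frac{s\,\bar z}{|z|^2},\qquad F(R_0)\to\tfrac12.$$
For a tangent vector $w$,
$$\bar\partial_{\bar w}\zeta=F'(R)\,\frac{z\cdot\bar w}{2R}\,Y-sF\Big(\frac{\bar w}{R^2}-\frac{(z\cdot\bar w)\,\bar z}{R^4}\Big).$$
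Taking $w$ orthogonal to $z$ and $\bar z$ gives $|s||F|R^{-2}\le|\bar\partial\zeta|$. Next take $w=Y$. Since $z\cdot\overline Y=|Y|^2\ge\frac34R^2$, we obtain $R|F'|\le C|\bar\partial\zeta|$. Therefore
$$\mathcal E\ge c\int_{\sqrt{2|s|}}^{R_0}\big(R^2|F'|^2+|s|^2R^{-4}|F|^2\big)R^{2n-3}\,dR.$$

We may assume that $\mathcal E\le|s|$, since otherwise there is nothing to prove. By the Cauchy-Schwarz inequality,
$$|F(R)-F(R_0)|^2\le C\mathcal ER^{2-2n}\le C|s|^{1/n}\qquad\text{for }R\ge|s|^{1/2n}.$$
So $|F|\ge\frac14$ in this range, and
$$\mathcal E\ge c|s|^2\int_{|s|^{1/2n}}^{R_0}R^{2n-7}dR\ge c\,\Psi(|s|).\qquad∎$$

**Proposition 5.4.** *Along an adapted sequence, $\kappa(t_i)\ge c\,\Psi(|s_i|)$.*

*Proof.* We may assume that $\kappa(t_i)\to0$. Let $d=\dim\mathrm{Aut}(X)$. Take $d+1$ orthonormal eigenfunctions of $\square$, with eigenvalues in $[1,1+\kappa(t_i)]$. By the Sobolev inequality they are bounded in $L^{2n/(n-1)}$, so their $L^2$ mass does not concentrate at the nodes. By elliptic estimates they subconverge, smoothly on $X_0^{\rm reg}$, to orthonormal functions of mean zero.

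The gradients of these limits are linearly independent, and they are holomorphic by (2.2). Since $X_0$ is normal, (H3) shows that they span $H^0(X_0^{\rm reg},T_{X_0})$, which contains $\xi|_{X_0}$.

A fixed linear combination of the gradients of our eigenfunctions therefore gives fields $\zeta_i\to\xi|_{X_0}$. By (2.2), $\|\bar\partial\zeta_i\|^2\le C\kappa(t_i)$. By Theorem 4.4, the left hand side is at least $c\,\mathcal E_i$. Lemma 5.3 concludes. ∎

## 6. Resolution of the differential inequalities

Set $\psi(t)=\Psi(\mathbf s(t))$, and write $\mathcal D(t)$ for $\mathcal D(\phi_t)$. By Lemma 2.3, $\psi\to0$. In particular the flow is never stationary, so $A>0$. Lemmas 2.1 and 2.3 and Proposition 5.4 give, for large $t$,
$$\dot A\le-c\psi A,\qquad|\dot\psi|\le CA\psi,\qquad\dot{\mathcal D}\le-cA^2.\tag{6.1}$$
By Corollary 5.2, for every $\eta>0$ there is $C_\eta$ such that, for large $t$,
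$$0\le\mathcal D\le C_\eta\psi+\eta A.\tag{6.2}$$

**Proposition 6.1.** *We have $\psi(t)\asymp1/t$.*

*Proof.* **Step 1. Upper bound.** For $c_1>0$ small, (6.1) shows that $A-c_1\psi$ is nonincreasing. It tends to $0$, so $A\ge c_1\psi$. Using this, $\mathcal D-c_2\psi$ is nonincreasing for $c_2>0$ small, and it tends to $0$ as well. Hence
$$\mathcal D\ge c_2\psi.\tag{6.3}$$
Now (6.2) gives $\mathcal D\le CA$. So $\dot{\mathcal D}\le-c\mathcal D^2$ and $\mathcal D\le C/t$. By (6.3), $\psi\le C/t$.

**Step 2. Comparison of $\mathcal D$ and $\psi$.** Whenever $\mathcal D\ge2C_\eta\psi$, (6.2) gives $\mathcal D\le2\eta A$. At such times
$$\frac d{dt}\log\frac{\mathcal D}\psi\le-\frac{cA^2}{\mathcal D}+CA\le\Big(C-\frac c{2\eta}\Big)A.$$
Fix $\eta$ so small that the right hand side is negative. It follows that $\mathcal D\le C\psi$ for large $t$.

**Step 3. Lower bound.** For any $\delta>0$, (6.1) and Step 2 give
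$$\frac d{dt}\frac1\psi\le\frac{CA}\psi\le C_\delta+\delta\frac{A^2}{\psi^2}\le C_\delta+C\delta\,\frac d{dt}\frac1{\mathcal D}.$$
Integrating and using (6.3), we get $1/\psi\le C+C_\delta t+C\delta/(c_2\psi)$. For $\delta$ small the last term can be absorbed, and $1/\psi\le Ct$. ∎

*Proof of the Main Theorem.* Item 2 was proved in Theorem 4.4. That theorem and Lemma 2.3 also give $K(t)\asymp\mathbf s(t)^{-(n-1)/n}$. By Proposition 6.1, $\mathbf s(t)\asymp(t\log t)^{-1/2}$ if $n=3$, and $\mathbf s(t)\asymp t^{-1/2}$ if $n\ge4$. Item 1 follows. ∎

## 7. An example

We now prove Corollary 1.1. The threefold in question is the general member of family 2.26 of Mori and Mukai. It is known to be strictly K-semistable [ACC], but we check (H1)–(H3) directly.

### 7.1. The degeneration

Consider the quadrics
$$\mathcal Q_s=\{x_0x_3-x_1x_2=s\,x_4^2\}\subset\mathbb P^4.$$
They all contain the surface $D=\mathcal Q_s\cap\{x_4=0\}\simeq\mathbb P^1\times\mathbb P^1$ and the twisted cubic $\Gamma=\{[a^3:a^2b:ab^2:b^3:0]\}$. In affine coordinates on $D$, $\Gamma$ is the curve $y=x^2$, of bidegree $(2,1)$. Every twisted cubic in $D$ is the graph of a degree two map, so this is the case considered in Corollary 1.1.

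Let $\mathcal X$ be the blow-up of the total space along $\Gamma\times\mathbb C$. It is smooth, and $\mathbb C^*$ acts with weights $(-1,0,1,2,0)$ on the $x_j$ and weight $1$ on $s$. The only singular point of $X_0$ is the vertex of $\mathcal Q_0$, a node. Since $\Gamma$ is cut out by quadrics, $-K=3H-E$ is ample on every fiber. This proves (H1).

The group $\mathrm{Aut}^\circ(X_s)$ is the connected stabilizer of $\Gamma$ in $\mathrm{Aut}(\mathcal Q_s)$, and it preserves $D$. The connected stabilizer of $\Gamma$ in $\mathrm{Aut}(D)$ is $\mathbb C^*$. For $s=0$ there are also the dilations of the cone. So the dimensions are $1$ and $2$, which proves (H3).

### 7.2. K-polystability of the central fiber

Let $G$ be generated by $\mathrm{Aut}^\circ(X_0)$ and the involution exchanging $x_j$ and $x_{3-j}$ for $0\le j\le3$. Let $\beta(v)$ denote the Fujita-Li invariant of a valuation $v$. By [Zhu], it suffices to prove that $\beta(v)\ge0$ for all $G$-invariant divisorial valuations, with equality only for those induced by one-parameter subgroups.

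Trivialize $K_{X_0}$ on the affine cone by the residue form, which has weight $2$. Decomposing functions by degree,
$$H^0(X_0,-mK_{X_0})=\bigoplus_{0\le k\le3m}H^0\big(D,\mathcal O(k,k)-(k-2m)_+\Gamma\big).$$
Put $q=k/m$. After dividing by $m$, the moving part has class $(q,q)$ for $q\le2$, and $(4-q,2)$ for $2\le q\le3$. The limiting distribution of $q$ therefore has density $\frac3{17}q^2$ on $[0,2]$ and $\frac6{17}(4-q)$ on $[2,3]$. The mean of $q$ is $2$, and the mean of $(q-2)_+$ is $\frac4{17}$.

An invariant valuation is given by $v(f)=w(f)+\lambda k$ for $f$ of degree $k$, where $w$ is a $G$-invariant valuation on $D$ and $\lambda\in\mathbb R$. The number $\lambda$ contributes $2\lambda$ both to the log discrepancy and to the expected vanishing order. Hence
$$\beta(v)=A_D(w)-\tfrac4{17}\,w(\Gamma)-S_{\rm mov}(w),$$
where $A_D(w)$ is the log discrepancy and $S_{\rm mov}(w)$ is the average vanishing order of the moving parts.

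If $w$ is trivial, then $\beta(v)=0$ and $v$ is induced by the dilations. Suppose that $w$ is nontrivial. The group $G$ has no fixed point on $D$, and its irreducible invariant curves are $y=\pm x^2$. So, after scaling, $w$ is the order of vanishing along one of these two curves.

For a class $(a,b)$ with $a\le2$, the average vanishing order along a curve of bidegree $(2,1)$ is at most
$$\frac1a\int_0^{a/2}(a-2x)\,dx=\frac a4\le\frac12.$$
Thus $\beta(v)\ge1-\frac4{17}-\frac12>0$. This proves (H2).

Corollary 1.1 now follows from the Main Theorem, since, up to scaling, the unnormalized flow is $(T-\tau)\,\omega_t$ with $t=-\log(1-\tau/T)$. ∎
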